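\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[headings]{fullpage}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\kbar}{{\bar k}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{Rank}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\title[Curves with additive coefficients]
{On the arithmetic of elliptic curves\\ with additive coefficients}
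\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a finite field of odd characteristic $p$. We prove the
conjecture of Birch and Swinnerton-Dyer, including the finiteness of
$\sha$, for every elliptic curve $y^2=x^3+A_2x^2+A_4x+A_6$ over $k(t)$
whose coefficients are additive polynomials plus constants. There is no
hypothesis on the degrees or on the rank, and the theorem extends to
Jacobians of any genus. The class contains families with arbitrarily many
moduli whose members descend to no smaller function field. For
$p\equiv1\pmod6$ it also contains infinitely many curves with
$\sha(E)\cong(\Z/M\Z)^2$, where $M$ is about the square root of the
exponential height, which is as large as the exponent of $\sha$ can be.
The main tool is a second fibration on the elliptic surface, whose fibers
may vary in moduli but have isogenous Jacobians.
\end{abstract}

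\subjclass[2020]{Primary 11G05, 11G40; Secondary 14G10, 14J27}
\maketitle

\section{Introduction}
Let $k$ be a finite field of odd characteristic $p$ with $r$ elements.
Call a polynomial \emph{affine} if it has the form
$a+a_0t+a_1t^p+\cdots+a_nt^{p^n}$, and \emph{additive} if moreover $a=0$.
This paper concerns the elliptic curves
\begin{equation}\label{eq:E}
E:\quad y^2=x^3+A_2(t)x^2+A_4(t)x+A_6(t),\qquad A_i\in k[t]\text{ affine},
\end{equation}
over $K=k(t)$. The curves $y^2=x^3+t^q-t$ of Griffon and Ulmer \cite{GU}
are the simplest examples. Those are isotrivial, but a typical curve
\eqref{eq:E} is not.

Our main result is that \emph{every curve \eqref{eq:E} has finite
Tate--Shafarevich group and satisfies the full conjecture of Birch and
Swinnerton-Dyer} (BSD). The same holds for the Jacobian of $y^m=F(x,t)$
whenever $p\nmid m$ and $F$ is affine in $t$, and for two further classes
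of curves, one of which includes elliptic curves in characteristic $2$.
See Theorem~\ref{thm:BSD} and Corollary~\ref{cor:BSD}.

Without a restriction on the analytic rank, BSD over function fields has
been known in three main situations. The first is that of isotrivial curves
\cite{Tate66a,Milne68}. The second is that of very small height, such as
elliptic K3 surfaces \cite{ASD}; see also \cite{HYZ}. The third consists
of surfaces dominated by products of curves: the four-monomial surfaces of
Shioda \cite{Shioda,Ulmer07}, and the constructions of Berger
\cite{Berger} and of Pries and Ulmer \cite{PU}. These last examples come
in Kummer or Artin--Schreier towers over elliptic curves with a bounded
number of bad fibers. By contrast, for $p>3$ our theorem applies to
\begin{equation}\label{eq:I}
y^2=x^3+\big(a+a_1t^p+\cdots+a_nt^{p^n}\big)x+t,
\qquad n\ge1,\quad aa_n\neq0.
\end{equation}
These curves have $3p^n+1$ singular geometric fibers, depend on $n$ moduli,
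and are not pulled back along any map of degree greater than one
(Proposition~\ref{prop:I}). Each of them acquires arbitrarily large rank
under base changes that stay in the class \eqref{eq:E}
(Theorem~\ref{thm:rank}).

Our second result is about the structure of $\sha$. Consider
\begin{equation}\label{eq:II}
y^2=x^3+A(t),\qquad p\equiv1\ (\mathrm{mod}\ 6),\quad
A\text{ additive and separable of degree }N>1,
\end{equation}
and let $H(E)$ be the exponential differential height. For $A=t^q-t$ it is
proved in \cite{GU} that $|\sha(E)|=H(E)^{1+o(1)}$, an instance of the
Brauer--Siegel estimate discussed in \cite{HP,UlmerBS}. We extend this to
all $A$, and we show that for infinitely many $A$ over any given $k$,
\[
\sha(E)\cong(\Z/M\Z)^2\quad\text{with}\quad M=H(E)^{1/2+o(1)}
\]
(Theorem~\ref{thm:sha}). Thus the whole group is accounted for by two
elements of exponentially large order. The exponent $1/2$ cannot be
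increased: a finite $\sha(E)$ has the form $G\times G$, and its order is at
most $H(E)^{1+o(1)}$ by \cite{HP}.

The proof of BSD is short. We view \eqref{eq:E} as a surface and project it
to the $x$-line instead of the $t$-line. The fibers are curves
$y^2=(\text{affine polynomial in }t)$. They have large genus and in general
are not isomorphic to one another, but their Jacobians are all isogenous.
For this fibration BSD reduces to the constant case, and the Tate
conjecture for the surface carries the result back to $E$. The
decomposition of these Jacobians is classical (compare \cite{GS}), as is
the passage between BSD and the Tate conjecture. What we believe to be new
is their use together.

We do not settle either of the two main open problems in this area, namely
BSD for all elliptic curves over $K$, and the question raised in \cite{HP}
of whether the Brauer--Siegel ratio can have a limit smaller than $1$.
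Corollary~\ref{cor:slopes} indicates why our method does not reach a
general elliptic curve.

We proceed as follows. Section~\ref{s:first} fixes notation and describes
the families \eqref{eq:I} and \eqref{eq:II}. In Section~\ref{s:L} we use
Gauss sums to identify $L(E,T)$ with an abelian $L$-function.
Section~\ref{s:curves} studies the fibers of the second fibration, and
Section~\ref{s:BSD} proves BSD. Ranks are the subject of
Section~\ref{s:rank}. Section~\ref{s:selmer} bounds the number of
generators of $\sha$, and Section~\ref{s:size} estimates its order. The
results are collected in the table.

\renewcommand{\arraystretch}{1.3}
\begin{center}
\begin{tabular}{c|c|c|}
 & family \eqref{eq:I} & family \eqref{eq:II}\\ \hline
BSD & \multicolumn{2}{c|}{holds, as for every curve \eqref{eq:E}
 (Corollary~\ref{cor:BSD})}\\ \hline
$L(E,T)$ & \multicolumn{2}{c|}{abelian, up to a Gauss sum
 (Theorem~\ref{thm:L})}\\ \hline
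$j(E)$ & non-constant of degree $3p^n$ & $0$\\ \hline
rank & unbounded under $t\mapsto t^q+t$ & $0$\\
 & (Theorem~\ref{thm:rank}) & (Proposition~\ref{prop:order})\\ \hline
$\sha(E)$ & finite & order $H(E)^{1+o(1)}$;\\
 & & $\cong(\Z/M\Z)^2$ infinitely often\\
 & (Corollary~\ref{cor:BSD}) & (Theorem~\ref{thm:sha})\\ \hline
\end{tabular}
\end{center}

\section{First results}\label{s:first}

\subsection{Notation}
Throughout, $k$ is a finite field of characteristic $p$ and cardinality
$r$, $k_n$ is its extension of degree $n$ in an algebraic closure $\kbar$,
and $K=k(t)$. The letter $\ell$ denotes a prime other than $p$. In
Sections~\ref{s:curves} and~\ref{s:BSD} we allow $p=2$.

For an abelian variety $J$ over a global function field, ``BSD holds''
means that the Mordell--Weil rank equals $\ord_{s=1}L(J,s)$, that $\sha(J)$
is finite, and that the conjectural formula for the leading coefficient is
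true. For a non-constant elliptic curve $E/K$ we write $L(E,T)$ with
$T=r^{-s}$, and we put $H(E)=r^{\deg\omega_E}$, where $\deg\omega_E$ is one
twelfth of the degree of the minimal discriminant. If $\rho$ is the rank,
the formula reads
\begin{equation}\label{eq:BSD}
\left.\frac{L(E,T)}{(1-rT)^\rho}\right|_{T=1/r}
=\frac{r}{H(E)}\cdot
\frac{|\sha(E)|\Reg(E)\prod_vc_v}{|E(K)_{\mathrm{tors}}|^2}.
\end{equation}
Here the $c_v$ are the Tamagawa numbers, and heights are normalized to be
rational. Background may be found in \cite{Ulmer11,Ulmer14}.

\subsection{Additive polynomials}
The \emph{weight} of a polynomial in $t$ is the largest base-$p$ digit sum
of an exponent occurring in it. The affine polynomials are those of weight
at most $1$. If $A$ is affine and $B$ is additive, then $A\circ B$ is
affine. The roots of a separable additive polynomial $\varphi$ over an
algebraically closed field form an $\F_p$-vector space $V$, and
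$\varphi:\A^1\to\A^1$ is an \'etale Galois cover with group $V$.

\begin{lemma}\label{lemma:hyperplane}
Let $\varphi$ and $V$ be as above, and let $W\subset V$ have index $p$.
There are a separable additive polynomial $z$ with group of roots $W$ and a
constant $\beta\ne0$ such that $z^p-z=\beta\varphi$.
\end{lemma}

\begin{proof}
The polynomial $\prod_{w\in W}(t-w)$ is additive and maps $V$ onto an
$\F_p$-line. Let $z$ be a multiple of it with $z(V)=\F_p$. Then $z^p-z$ and
$\varphi$ both have degree $|V|$ and vanish on $V$.
\end{proof}

In particular, the rank one sheaf $\LL_\theta$ on $\A^1$ attached to the
cover $\varphi$ and a non-trivial character $\theta$ of $V$ has Swan
conductor $1$ at infinity.

\begin{prop}\label{prop:I}
Let $p>3$, let $E$ be a curve \eqref{eq:I}, and put $N=p^n$.
\begin{enumerate}
\item Over $\kbar$, the curve $E$ has $3N$ bad fibers in $\A^1$, all of
type $\mathrm{I}_1$, and additive reduction at infinity.
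\item The curve $E$ over $\kbar(t)$ is not the base change of an elliptic
curve over a field $K_0$ with $\kbar\subset K_0\subsetneq\kbar(t)$.
\item Up to isomorphisms and automorphisms of $\P^1_\kbar$, the curves
\eqref{eq:I} with given $n$ depend on $n$ parameters.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A$ be the coefficient of $x$ and put $D=4A^3+27t^2$. Then $D'=54t$ and
$D(0)\ne0$, so $D$ is square-free of degree $3N$. We have
\[
j-1728=-1728\cdot27\,t^2/D.
\]
So $j$ has degree $3N$, and $j^{-1}(1728)$ consists of $0$ and $\infty$,
with multiplicities $2$ and $3N-2$. At infinity $j$ is regular and the
discriminant has odd valuation, so the reduction is additive. This gives
(1).

Suppose that $E$ descends to $K_0$. Then $j\in K_0$, so $K_0=\kbar(\phi)$
and $j=j_0\circ\phi$ by L\"uroth's theorem. Both $\deg\phi$ and $\deg j_0$
divide $3N$, so both are odd. If $\phi(0)\ne\phi(\infty)$, then $\phi$ is
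totally ramified at $0$. Hence $\deg\phi$ divides $2$, and $K_0=\kbar(t)$.
If $\phi(0)=\phi(\infty)$, then $j_0$ is totally ramified over $1728$.
Hence $\deg j_0$ divides $2$, and $K_0=\kbar(j)$. The relation
$j-1728=c_6^2/\Delta$ shows that any model over $\kbar(j)$ has a
discriminant of odd valuation at $j=1728$. After base change the valuation
at $t=0$ is $2$ modulo $4$, contradicting the good reduction of $E$ there.
This proves (2).

An automorphism of $\P^1$ matching the $j$-invariants for $A$ and
$\tilde A$ fixes $0$ and $\infty$. It is therefore $t\mapsto ct$, and
$\tilde A(t)^3=c^{-2}A(ct)^3$. Conversely this relation makes the curves
isomorphic. The equivalence classes in the $(n+1)$-dimensional space of
coefficients thus have dimension $1$, which is (3).
\end{proof}

\begin{prop}\label{prop:II}
Let $E$ be a curve \eqref{eq:II}. Then $H(E)=r^{(N+5)/6}$, all the $c_v$
equal $1$, and $E(\kbar(t))$ is torsion-free.
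\end{prop}

\begin{proof}
Since $N\equiv1\pmod6$, the reduction has type $\mathrm{II}$ at the zeroes
of $A$ and type $\mathrm{II}^*$ at infinity, and it is good elsewhere. The
first two claims follow. Over $\kbar(t,A^{1/6})$ the curve becomes the
constant curve $E_0:y^2=x^3+1$, whose torsion points are constant. A
torsion point of $E(\kbar(t))$ is thus a point of $E_0(\kbar)$ fixed by
$\mu_6\subset\mathrm{Aut}(E_0)$. It is zero because $1-\zeta_6$ is a unit
of $\Z[\zeta_6]$.
\end{proof}

\section{Elementary calculation of the $L$-function}\label{s:L}
In this section $p$ is odd. Nothing here is needed for the proof of BSD.

\subsection{Gauss sums}\label{ss:gauss}
Fix a non-trivial character of $\F_p$ with values in
$\overline\Q\subset\mathbb{C}$, and let $\psi_n$ be its composition with
the trace from $k_n$. For a non-trivial character $\chi$ of $k^\times$, let
$\chi_n$ be its composition with the norm from $k_n$, extended by
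$\chi_n(0)=0$. Put $G(\chi)=-\sum_{s\in k}\chi(s)\psi_1(s)$. This number
has absolute value $r^{1/2}$, and the Hasse--Davenport relation gives
\begin{equation}\label{eq:gauss}
\sum_{s\in k_n}\chi_n(s)\psi_n(sz)=-\overline{\chi_n(z)}\,G(\chi)^n
\qquad(z\in k_n).
\end{equation}
Let $\lambda$ be the quadratic character, and let $\ord$ be a $p$-adic
valuation of $\overline\Q$ with $\ord r=1$. Then $\ord G(\lambda)=1/2$. If
$p\equiv1\pmod3$, then by Stickelberger's theorem the two cubic Gauss sums
have valuations $1/3$ and $2/3$. See \cite[\S3]{GU}.

\subsection{The dual curve}
Write the right-hand side of \eqref{eq:E} as
\[
F(x,t)=f(x)+\sum_{j=0}^ef_j(x)\,t^{p^j},
\]
and let $Y\subset\A^1\times\mathbb{G}_m$ be the curve
\[
Y:\quad\sum_{j=0}^e\big(sf_j(x)\big)^{p^{e-j}}=0,\qquad s\neq0.
\]
It carries the abelian $L$-function
\[
\Lambda(T)=\exp\Big(\sum_{n\ge1}\frac{T^n}{n}
\sum_{(x,s)\in Y(k_n)}\lambda_n(s)\,\psi_n\big(sf(x)\big)\Big).
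\]

\begin{thm}\label{thm:L}
Assume that the equation \eqref{eq:E} is minimal at all finite places and
that $E$ has additive reduction at infinity. Then
\[
L(E,T)=\Lambda\big(rT/G(\lambda)\big).
\]
\end{thm}

The hypotheses hold for the families \eqref{eq:I} (with $p>3$) and
\eqref{eq:II}, by Section~\ref{s:first}.

\begin{proof}
Under the hypotheses, $\log L(E,T)=\sum_nS_nT^n/n$ with
\[
S_n=-\sum_{x,t\in k_n}\lambda_n(F(x,t))
=G(\lambda)^{-n}\sum_{x,s\in k_n}\lambda_n(s)\psi_n(sf(x))
\sum_{t\in k_n}\psi_n\Big(\sum_jsf_j(x)t^{p^j}\Big).
\]
The second equality is \eqref{eq:gauss}. We have
$\psi_n(ct^{p^j})=\psi_n(c^{1/p^j}t)$. The sum over $t$ is therefore $r^n$
if $\sum_j(sf_j(x))^{1/p^j}=0$, and it vanishes otherwise. Raising this
condition to the power $p^e$ gives the equation of $Y$.
\end{proof}

For example, for \eqref{eq:I} put $N=p^n$ and
$S(w)=-\sum_{j=1}^na_j^{1/p^j}w^{p^{n-j}}$. The points of $Y$ are
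parametrized by $s=S(w)$ and $sx=w^N$. So $\Lambda$ is the $L$-function of
the character $\lambda(S)\psi(w^{3N}/S^2+aw^N)$ on the line with the zeroes
of $S$ removed, even though $E$ has no complex multiplication.

\begin{cor}\label{cor:slopes}
Under the hypotheses of Theorem~\ref{thm:L}, every inverse root of $L(E,T)$
has valuation at least $1/2$.
\end{cor}

\begin{proof}
By its Euler product, the polynomial $\Lambda$ has algebraic integer
coefficients and constant term $1$. Its inverse roots are therefore
algebraic integers.
\end{proof}

An ordinary elliptic surface with $\deg\omega_E\ge2$ has an inverse root of
valuation $0$, so its $L$-function is never of this form.

\begin{cor}\label{cor:L}
Let $E$ be a curve \eqref{eq:II}, with $A=\sum_{j=0}^ea_jt^{p^j}$. Let $O$
be the set of Galois orbits of the $N-1$ non-zero roots of
$A^*(s)=\sum_j(a_js)^{p^{e-j}}$. Fix a cubic character $\chi$ of $k^\times$
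and put $u_\pm=G(\chi^{\pm1})/G(\lambda)$. For $o\in O$ and $s\in o$, put
$\zeta_o=(\lambda\chi^{-1})_{|o|}(s)\in\mu_6$. Then
\[
L(E,T)=\prod_{o\in O}\prod_\pm\Big(1-\zeta_o^{\pm1}(u_\pm rT)^{|o|}\Big).
\]
\end{cor}

\begin{proof}
As $a_0a_e\ne0$, the polynomial $A^*$ is separable of degree $N$. The curve
$Y$ is the union of the lines $s=\text{constant}$ indexed by its non-zero
roots. If $s\in o$ and $|o|$ divides $n$, then counting cube roots and
applying \eqref{eq:gauss} gives
\[
\lambda_n(s)\sum_{x\in k_n}\psi_n(sx^3)
=-\sum_\pm\zeta_o^{\pm n/|o|}G(\chi^{\pm1})^n.
\]
Substitute this into the definition of $\Lambda$.
\end{proof}

For $A=t^q-t$ this is the formula of \cite[\S4]{GU}.

\section{Auxiliary curves}\label{s:curves}
Let $\Omega$ be an algebraically closed field of characteristic $p$. We say
that a smooth projective curve over $\Omega$ is \emph{isogeny-constant} if
its Jacobian is isogenous to the base change of an abelian variety over
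$\overline\F_p$. This includes curves of genus $0$.

\subsection{Three types of equation}\label{ss:types}
We consider the following equations, in which $F$ is a polynomial in $t$.
\begin{enumerate}
\item[(A)] $y^m=F$, where $p\nmid m$ and $F$ is affine.
\item[(S)] $y^m=F=at^{q+1}+bt^q+ct+d$, where $q$ is a power of $p$ and
$m\mid q+1$.
\item[(Q)] $y^p-y=F$, where $F$ has weight at most $2$.
\end{enumerate}

\begin{prop}\label{prop:fibers}
Let $y$ satisfy an equation of type \textup{(A)}, \textup{(S)} or
\textup{(Q)} with $F\in\Omega[t]$. Then the smooth projective curve $D$
with function field $\Omega(t,y)$ is isogeny-constant.
\end{prop}

\begin{proof}
We may assume that $F$ is not constant.

\emph{Type} (A). Write $F=(\varphi+c)^{p^i}$ with $\varphi$ additive and
separable. As $p\nmid m$, we have
$\Omega(t,F^{1/m})=\Omega(t,(\varphi+c)^{1/m})$. A translation of $t$
removes $c$, so we may take $D$ to be $y^m=\varphi(t)$. The group $V$ of
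roots of $\varphi$ acts on $D$ by translating $t$, and $D/V$ is the
$y$-line. Let $W\subset V$ have index $p$. By
Lemma~\ref{lemma:hyperplane}, $D/W$ is the curve $z^p-z=\beta y^m$.
Rescaling $y$ identifies it with
\[
C_m:\quad z^p-z=y^m,
\]
which is defined over $\F_p$. The trivial character of $V$ does not occur
in $H^1(D,\overline\Q_\ell)$, and every other character is trivial on
exactly one $W$. Hence $H^1(D)=\bigoplus_WH^1(D/W)$, and the quotient maps
induce an isogeny
\[
\Jac(D)\longrightarrow\prod_W\Jac(D/W)\cong\Jac(C_m)^{(|V|-1)/(p-1)}.
\]

\emph{Type} (S). If $a=0$, the equation has type (A). Otherwise let $\tau$
be a root of $F$ and put $t=\tau+1/u$. Then
\[
\big(u^{(q+1)/m}y\big)^m=(a\tau^q+c)u^q+(a\tau+b)u+a,
\]
which again has type (A).

\emph{Type} (Q). We may alter $F$ by $h^p-h$ for any $h\in\Omega[t]$. This
brings it to the form $tR(t)+bt$ with $R=\sum_{i=0}^nc_it^{p^i}$, where
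$c_0=0$ if $p=2$. If $R=0$, then $D$ is rational, so let $c_n\ne0$.
Replacing $t$ by $t+v$ and reducing again changes $b$ to
\[
b+\sum_{i=0}^n\big(c_iv^{p^i}+(c_iv)^{1/p^i}\big).
\]
The $p^n$-th power of this expression is a non-constant polynomial in $v$.
We may therefore assume that $b=0$.

Van der Geer and van der Vlugt \cite{GV} proved that the curves
$y^p-y=tR(t)$, with $R$ an additive polynomial over a finite field, are
supersingular. Spread $D$ out to a smooth proper family of such curves over
an integral scheme of finite type over $\F_p$. The Newton polygon is
constant on a dense open subset \cite[Thm.~2.3.1]{Katz}, which contains a
closed point. So all slopes of $\Jac(D)$ equal $1/2$. By
\cite[Thm.~4.2]{Oort}, an abelian variety over $\Omega$ with this property
is isogenous to a power of a supersingular elliptic curve, and such an
elliptic curve is defined over $\overline\F_p$.
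\end{proof}

\section{The second fibration and the BSD conjecture}\label{s:BSD}

\subsection{The Tate conjecture}\label{ss:tate}
For a smooth, projective, geometrically connected surface $\mathcal{X}$
over a finite field, let $T(\mathcal{X})$ be the assertion that the rank of
its N\'eron--Severi group equals $-\ord_{s=1}\zeta(\mathcal{X},s)$. We use
four known facts, all of which are reviewed in \cite{Ulmer14}.
\begin{enumerate}
\item[(T1)] $T(\mathcal{X})$ holds if it holds over a finite extension of
the ground field. If there is a dominant rational map of surfaces
$\mathcal{X}'\dashrightarrow\mathcal{X}$, separable or not, then
$T(\mathcal{X}')$ implies $T(\mathcal{X})$ \cite[\S5]{Tate94}.
\item[(T2)] Let $X$ be a smooth, projective, geometrically connected curve
over a global function field $L$. Let $\mathcal{X}$ be a smooth projective
surface over the constant field of $L$ with function field $L(X)$. Then
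$T(\mathcal{X})$ holds if and only if
$\rk\Jac(X)(L)=\ord_{s=1}L(\Jac(X),s)$ \cite{Tate66b}.
\item[(T3)] For an abelian variety $J$ over $L$ one has
$\rk J(L)\le\ord_{s=1}L(J,s)$. If equality holds, then BSD holds for $J$
\cite{Tate66b,Milne75,KT}.
\item[(T4)] Equality holds if $J$ is the base change of an abelian variety
over the constant field of $L$ \cite{Tate66a,Milne68}.
\end{enumerate}

We can now prove the main theorem.

\begin{thm}\label{thm:BSD}
Let $C$ be a smooth, projective, geometrically connected curve over $k$.
Let $X$ be a smooth, projective, geometrically connected curve over
$K=k(t)$ with function field $k(C)(t,y)$, where $y$ satisfies an equation
of type \textup{(A)}, \textup{(S)} or \textup{(Q)} with $F\in k(C)[t]$.
Then BSD holds for $\Jac(X)$ and for each of its isogeny factors over $K$.
\end{thm}

\begin{proof}
Let $\mathcal{X}$ be a smooth projective surface over $k$ with function
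field $M=k(C)(t,y)$. Let $\Omega$ be the algebraic closure of $k(C)$ in an
algebraic closure of $M$. By Proposition~\ref{prop:fibers}, the curve
$D/\Omega$ with function field $\Omega(t,y)$ admits an isogeny
$\Jac(D)\to B\times\Omega$, where $B$ is an abelian variety over $\kbar$.

Choose a finite extension $L$ of $k(C)$ in $\Omega$, with constant field
$k'$, large enough that:
\begin{itemize}
\item $D$ has a smooth projective model $D_L$ over $L$, on which the
functions $t$ and $y$ are defined;
\item $B$ is defined over $k'$, and the isogeny is defined over $L$.
\end{itemize}
The field $L$ is a global function field. The rank and the $L$-function are
isogeny invariants, so (T4) gives the rank equality for $\Jac(D_L)$. Let
$\mathcal{X}'$ be a smooth projective surface over $k'$ with function field
$L(D_L)$. By (T2), $T(\mathcal{X}')$ holds.

The field $L(D_L)$ contains $M$ and $k'$, so $\mathcal{X}'$ dominates
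$\mathcal{X}\times_kk'$. By (T1), $T(\mathcal{X})$ holds. We now apply (T2)
a second time, to the curve $X$ over $K$, and obtain the rank equality for
$\Jac(X)$. Both sides of this equality are additive in products, so the
inequality in (T3) forces it for each isogeny factor as well. The second
part of (T3) finishes the proof.
\end{proof}

\begin{cor}\label{cor:BSD}
BSD holds, and in particular $\sha$ is finite, for the following abelian
varieties over $k(t)$.
\begin{enumerate}
\item For $p$ odd, the Jacobian of $y^2=\sum_iA_i(t)x^i$, where the $A_i$
are affine and the right-hand side is separable in $x$ of degree at least
$3$. This includes every elliptic curve \eqref{eq:E}.
\item The same, with the $A_i$ instead in the span of $1,t,t^q,t^{q+1}$ for
a single power $q$ of $p$.
\item For $p=2$, every elliptic curve $y^2+xy=x^3+A(t)x^2+B(t)$ in which
$A$ and $B$ have weight at most $2$.
\end{enumerate}
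\end{cor}

\begin{proof}
Take $k(C)=k(x)$. Parts (1) and (2) are types (A) and (S) with $m=2$. In
(3), the function $z=y/x$ satisfies $z^2+z=x+A+B/x^2$, which has type (Q).
\end{proof}

\section{Application to ranks}\label{s:rank}
The class \eqref{eq:E} is stable under additive base change. Zeroes of the
$L$-function that are forced by such a base change therefore yield rational
points. The sign argument below is due to Pries and Ulmer \cite[\S2]{PU},
following \cite{Ulmer07}; the new input is Corollary~\ref{cor:BSD}.

\begin{thm}\label{thm:rank}
Let $p>3$, let $E$ be any curve \eqref{eq:I}, and let $q=r^f$. Let $E_q$ be
obtained from $E$ by substituting $t^q+t$ for $t$. Then BSD holds for
$E_q$, and
\[
\rk E_q(K)\ge\frac{q-1}{2f}.
\]
\end{thm}

\begin{proof}
The coefficients of $E_q$ are affine, so BSD holds, and it suffices to
bound the analytic rank. Let $\mathcal{H}$ be the first cohomology group of
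$\P^1_\kbar$ with coefficients in the middle extension of
$T_\ell E_q\otimes\overline\Q_\ell$. Then
$L(E_q,T)=\det(1-rT\Fr\mid\mathcal{H})$. Poincar\'e duality and the Weil
pairing give a non-degenerate symmetric form on $\mathcal{H}$. It is
preserved by $\Fr$ and by the group $V=\{v:v^q+v=0\}$ of translations.

Decompose $\mathcal{H}=\bigoplus_\theta\mathcal{H}_\theta$ under $V$. For
$\theta\ne1$, the space $\mathcal{H}_\theta$ is isotropic and dual to
$\mathcal{H}_{\theta^{-1}}$. It is the cohomology of the middle extension
of $T_\ell E\otimes\LL_\theta$, up to inverting $\theta$. Since $p>3$, the
sheaf $T_\ell E$ is tame. By Proposition~\ref{prop:I}(1) and
Lemma~\ref{lemma:hyperplane}, the twist is totally wild at infinity, with
conductor exponent $4$ there, and its conductor on $\A^1$ has degree
$3p^n$. The Grothendieck--Ogg--Shafarevich formula \cite{Raynaud} gives
$\dim\mathcal{H}_\theta=3p^n$, which is odd.

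Frobenius permutes the $q-1$ non-trivial characters, and its $f$-th power
inverts them. So each orbit has even size $2e\le2f$, and $\Fr^e$ exchanges
$\mathcal{H}_\theta$ and $\mathcal{H}_{\theta^{-1}}$ for $\theta$ in that
orbit. In dual bases, the restriction $g$ of $\Fr^e$ to
$\mathcal{H}_\theta\oplus\mathcal{H}_{\theta^{-1}}$ has the form
$\left(\begin{smallmatrix}0&P\\{}^tP^{-1}&0\end{smallmatrix}\right)$, so
$\det g=-1$. Since $g$ is orthogonal on a space of even dimension,
\[
\det(1-g)=\det(1-g^{-1})=-\det(1-g).
\]
Thus $g$ fixes some $w\ne0$, and $w+\Fr w+\dots+\Fr^{e-1}w$ is a non-zero
vector fixed by $\Fr$. Distinct orbits give independent vectors, and there
are at least $(q-1)/2f$ orbits.
\end{proof}

\section{Algebraic analysis of $\sha(E)[\ell]$}\label{s:selmer}

\subsection{Primitive additive polynomials}\label{ss:primitive}
Large ranks arise when Frobenius has many short orbits on the roots of an
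additive polynomial. We now go to the other extreme, using a construction
of Ore \cite{Ore}. Let $\gamma$ generate $k_n^\times$, and let
$h(X)=\sum_{i=0}^nh_iX^i$ be its minimal polynomial over $k$. We call
\[
A(t)=\sum_{i=0}^nh_it^{r^i}
\]
a \emph{primitive} additive polynomial. It is separable of degree $r^n$,
and one exists for each $n\ge1$.

The group $V$ of roots of $A$ is an $n$-dimensional $k$-vector space, on
which the $r$-power map is linear and is annihilated by $h$. Hence
$V\cong k_n$, with Frobenius acting as multiplication by $\gamma$. It
follows that Frobenius is transitive on the non-zero elements of $V$ and on
the non-trivial characters of $V$. The polynomial
$A^*=\sum_ih_is^{r^{n-i}}$ of Corollary~\ref{cor:L} is, up to a scalar, the
primitive polynomial attached to $\gamma^{-1}$. So its non-zero roots also
form a single orbit.

The point of the next bound is that it is uniform in both $A$ and $\ell$.

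\begin{prop}\label{prop:selmer}
Let $p>3$, and let $E_1$ be an elliptic curve over $K$ with $\sigma\ge1$
geometric points of bad reduction in $\A^1$. Put
$\delta=\dim_{\F_\ell}E_1(\kbar(t))[\ell]$. Let $E$ be obtained from $E_1$
by substituting a primitive additive polynomial $A$ for $t$. Then
\[
\dim_{\F_\ell}\Sel_\ell(E)\le4\sigma-2+2\delta.
\]
\end{prop}

\begin{proof}
Let $U_1\subset\A^1$ be the locus of good reduction of $E_1$, and let
$U=A^{-1}(U_1)$. Selmer classes are unramified on $U$, so
$\Sel_\ell(E)\subset H^1(U,E[\ell])$. There is an exact sequence
\[
0\to H^1\big(k,H^0(U_\kbar,E[\ell])\big)\to H^1(U,E[\ell])
\to H^1(U_\kbar,E[\ell])^{\Fr}.
\]
As $\ell$ does not divide $|V|$, we have
\[
H^i(U_\kbar,E[\ell])\otimes\overline\F_\ell
=\bigoplus_\theta H^i\big(U_{1,\kbar},E_1[\ell]\otimes\LL_\theta\big),
\]
where $\theta$ runs over the $\overline\F_\ell$-valued characters of $V$.

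The sheaf $E_1[\ell]$ is tame, and $U_{1,\kbar}$ is affine with Euler
characteristic $1-\sigma$. We apply the Grothendieck--Ogg--Shafarevich
formula. For $\theta=1$, the groups $H^0$ and $H^1$ have dimensions
$\delta$ and $2\sigma-2+\delta$. For $\theta\ne1$, the twist is totally
wild at infinity with Swan conductor $2$, so $H^0=0$ and $\dim H^1=2\sigma$.

The left-hand term of the exact sequence thus has dimension at most
$\delta$. Frobenius permutes the summands with $\theta\ne1$ transitively,
so an invariant vector in their sum is determined by a single component.
The right-hand term therefore has dimension at most
$(2\sigma-2+\delta)+2\sigma$.
\end{proof}

\begin{cor}\label{cor:two}
If $E$ is a curve \eqref{eq:II} with $A$ primitive, then
$\dim_{\F_\ell}\sha(E)[\ell]\le2$ for every $\ell\ne p$.
\end{cor}

\begin{proof}
Take $E_1:y^2=x^3+t$. Then $\sigma=1$, and $\delta=0$ by
Proposition~\ref{prop:II}. The group $\sha(E)[\ell]$ is a quotient of
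$\Sel_\ell(E)$.
\end{proof}

\section{Archimedean size and exponent of $\sha(E)$}\label{s:size}
In this section $E$ is a curve \eqref{eq:II}. All constants depend only on
$k$.

\begin{thm}\label{thm:sha}\mbox{}
\begin{enumerate}
\item For every $A$,
\[
\log|\sha(E)|=\log H(E)+O\Big(\frac{N\log\log N}{\log N}\Big).
\]
\item The error term is sharp: there is a $c>0$ such that, for infinitely
many $A$, one has $\log|\sha(E)|\le\log H(E)-cN\log\log N/\log N$.
\item If $A$ is primitive, then $\sha(E)\cong(\Z/M\Z)^2$ with
\[
\log M=\tfrac12\log H(E)+O(\log N).
\]
\end{enumerate}
\end{thm}

Part (1) is proved by the method of \cite[\S11]{GU}. We begin with an exact
formula, in the notation of Corollary~\ref{cor:L}.

\begin{prop}\label{prop:order}
We have $E(K)=0$ and
\[
|\sha(E)|=\frac{H(E)}{r}\prod_{o\in O}\prod_\pm
\big(1-\zeta_o^{\pm1}u_\pm^{|o|}\big).
\]
This integer is prime to $p$.
\end{prop}

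\begin{proof}
By Section~\ref{ss:gauss}, the valuations of $u_+$ and $u_-$ are $1/6$ and
$-1/6$ in some order. The double product, which is $L(E,1/r)$, is therefore
non-zero of valuation $-(N-1)/6$. So the rank is $0$, and the remaining
claims follow from \eqref{eq:BSD} and Proposition~\ref{prop:II}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sha}}
The algebraic numbers $u_\pm$ have absolute value $1$, and their valuations
show that they are not roots of unity. For any such number $u$, the theory
of linear forms in logarithms \cite{BW} gives a constant $C$ with
$|1-u^d|\ge(d+1)^{-C}$ for all $d\ge1$. If $\zeta^6=1$, then
$|1-u^{6d}|/6\le|1-\zeta u^d|\le2$. Proposition~\ref{prop:order} thus
yields
\begin{equation}\label{eq:error}
\log|\sha(E)|=\log H(E)+O\Big(\sum_{o\in O}\log(1+|o|)\Big).
\end{equation}

At most $2\sqrt N$ elements of $\kbar$ have degree $\le\frac12\log_rN$ over
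$k$, and at most $2N/\log_rN$ orbits in $O$ are longer than this. Hence
$|O|\ll N/\log N$. By concavity, the sum in \eqref{eq:error} is at most
$|O|\log(1+N/|O|)$, which is an increasing function of $|O|$. This proves
(1).

For (2), Dirichlet's approximation theorem provides infinitely many $n$
with $|1-u_+^n|\le2\pi/n$. Take $N=r^n$ and $A=t^N-t$, so that $O$ is the
set of Galois orbits in $k_n^\times$. An orbit of size $n$ has $\zeta_o=1$
exactly when it consists of sixth powers. For large $n$ there are at least
$N/7n$ such orbits. We bound all the other factors in
Proposition~\ref{prop:order} by $2$, and obtain
\[
\log|\sha(E)|\le\log H(E)-\frac{N}{7n}\log\frac{n}{2\pi}
+O\Big(\frac Nn\Big),
\]
as required.

Finally, let $A$ be primitive. By Corollary~\ref{cor:two} and
Proposition~\ref{prop:order}, the finite group $\sha(E)$ is generated by
two elements. Its Cassels--Tate pairing is non-degenerate and alternating
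(see \cite{PS}), so $\sha(E)\cong(\Z/M\Z)^2$ for some $M$. By
Section~\ref{ss:primitive}, the set $O$ consists of one orbit, of size
$N-1$. Now \eqref{eq:error} gives (3). \qed

\medskip
The order of a class in $\sha(E)$ divides the degree of every extension
over which the corresponding torsor has a point. Part (3) therefore has the
following consequence.

\begin{cor}
Let $p\equiv1\pmod6$. There is a sequence of genus one curves over $k(t)$,
with Jacobians $E$ satisfying $H(E)\to\infty$, such that each curve has a
point over every completion of $k(t)$, while all of its closed points have
degree at least $H(E)^{1/2}(\log H(E))^{-O(1)}$.
\end{cor}

\end{document}
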